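\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\tr}{tr}
\newcommand{\an}{\mathrm{an}}
\newcommand{\mcal}{\mathcal}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\renewcommand{\P}{\mathbf P}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\Qp}{\overline{\mathbf Q}_p}
\newcommand{\tube}[1]{\mathopen]#1\mathclose[}

\title{Ceresa cycles of \'etale covers modulo algebraic equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

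\begin{document}
\maketitle

\section*{Introduction}

Let $Y$ be a smooth projective curve over an algebraically closed field of
characteristic $0$, embedded in its Jacobian. The Ceresa cycle $Y-[-1]_*Y$ is
homologically trivial. Its class modulo algebraic equivalence does not depend on
the embedding, and it is zero if $Y$ is hyperelliptic. We ask whether, starting
from an arbitrary curve $X$ of genus at least $2$, one can make this class of
infinite order by passing to a finite \'etale cover $Y$ of $X$.

In \cite{ceresa}, G. Ceresa proved that the class is nonzero for a very general
curve of genus at least $3$. This says nothing about a given curve, nor about
the covers of a given curve, which form a countable set. Over number fields the
first example was the Fermat quartic, treated by B. Harris \cite{harris} and, for
the infinite order, by S. Bloch \cite{bloch}. This answers our question when
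some \'etale cover of $X$ dominates that quartic. There are also
non-hyperelliptic curves for which the class is torsion \cite{bs}. Modulo
\emph{rational} equivalence, the Ceresa cycle is now known to have infinite
order for many Fermat curves \cite{em}, for modular curves of large level
\cite{klqy} and on a dense open subset of the moduli space \cite{gz}. These
statements do not imply the corresponding ones for algebraic equivalence. We
answer the question for all curves.

\begin{thm}[{th. \ref{main}}]
Let $X$ be a smooth projective curve of genus at least $2$ over an algebraically
closed field of characteristic $0$. There is a connected finite \'etale cover
$Y\to X$ such that the Ceresa cycle of $Y$, and of every curve dominating $Y$,
has infinite order modulo algebraic equivalence.
\end{thm}

The method produces many independent cycles. Let $\Griff^2$ be the group of
homologically trivial cycles of codimension $2$ modulo algebraic equivalence.

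\begin{thm}[{th. \ref{rank}}]
For $X$ as above, there are $c>0$ and connected finite \'etale covers $Y\to X$ of
arbitrarily large genus $g_Y$ such that
$\dim_{\Q}\Griff^2(Y^3)\otimes\Q\geq c\,g_Y^2$.
\end{thm}

One can assume that the base field is $\Qp$. The nodes of a semistable reduction
of $Y$ correspond to open annuli $e\subset Y^{\an}$, of length $\ell(e)$. If
$\alpha,\beta,\gamma$ are holomorphic forms on $Y$, and if $\beta$ and $\gamma$
have no residue on these annuli, we set
\[
\delta_Y(\alpha,\beta,\gamma)=\sum_e\ell(e)\,\Res_e(\alpha)\,
\Res_e\Big(\gamma\int\beta\Big).
\]

\begin{thm}[{cor. \ref{criterion}}]
If $\delta_Y\neq0$, the Ceresa cycle of $Y$ has infinite order modulo algebraic
equivalence.
\end{thm}

Testing algebraic equivalence against holomorphic $3$-forms goes back to
P. Griffiths and to \cite{harris}. One may view $\delta$ as an analogue of the
infinitesimal invariant of \cite{griffiths} in which the $p$-adic monodromy
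replaces a derivative, so that it makes sense for a single curve. The local term
$\Res_e(\gamma\int\beta)$ appears in the work of R. Coleman \cite{coleman} and is a
case of the double index of A. Besser \cite{besser}. Invariants of the Ceresa
cycle which depend only on the metrized dual graph were defined by I. Zharkov
\cite{zharkov} and by D. Corey, J. Ellenberg and W. Li \cite{cel}. They are torsion
when the lengths are rational.

The form $\delta_Y$ only involves the annuli on which $\alpha$ has a residue. It
can therefore be computed approximately as soon as one knows a part of
$Y^{\an}$, however complicated the rest may be. We check that $\delta\neq0$ for
an explicit curve of genus $5$, and hence for a \emph{ramified} cover $W$ of $X$.
We then construct an \emph{\'etale} cover of $X$ which contains all of $W^{\an}$
except for finitely many arbitrarily small disks. This step rests on resolution
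of nonsingularities. That property originates in the work of A. Tamagawa
\cite{tamagawa}. In the form we need, it was proved for Mumford curves by
E. Lepage \cite{lepage} and for all hyperbolic curves by S. Mochizuki and
S. Tsujimura \cite{mt}.

\section{Residues on analytic curves}

We fix an odd prime $p$. Let $K=\C_p$, let $O$ be its ring of integers and $k$ its
residue field, with $v(p)=1$ and $|p|=p^{-1}$. Unless otherwise stated, varieties
are defined over $\Qp$, and curves are smooth, projective and connected. Models
are defined over the integers of a large enough finite extension of $\Q_p$.
Analytic spaces are Berkovich spaces over $K$, and $\Omega(Z)=H^0(Z_K,\Omega^1)$.
The tube $\tube Z$ of a subset $Z$ of a special fiber is its preimage by the
reduction map.

\subsection{The form $\delta$}

Let $e=\{0<v(u)<\ell(e)\}$ be an open annulus, oriented by $u$. For a form
$\eta=h\,du/u$ with $h=\sum a_nu^n$, let $\Res_e\eta=a_0$ and
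$\|\eta\|_e=\sup_e|h|$. The residue only depends on the orientation and changes
sign with it. It is multiplied by $m$ under pullback by a map of annuli of degree
$m$. On the complement of finitely many closed disks in a curve, the residues of
an analytic form along the ends add up to zero (see \cite{coleman}).

If $\beta=\sum b_nu^n\,du/u$ and $\gamma=\sum c_nu^n\,du/u$ have residue zero,
and $dF=\beta$, let
\[
I_e(\beta,\gamma)=\Res_e(F\gamma)=\sum_{n\neq0}\frac{b_nc_{-n}}n.
\]
Since $|b_nc_{-n}|\leq p^{-|n|\ell(e)}\|\beta\|_e\|\gamma\|_e$, one has
\begin{equation}\label{bound}
|I_e(\beta,\gamma)|\leq\kappa_e\|\beta\|_e\|\gamma\|_e,\qquad
\kappa_e=\max_{n\geq1}\,np^{-n\ell(e)}.
\end{equation}

A semistable model $\mcal C$ of a curve $C$ amounts to a finite set of points of
type $2$ of $C^{\an}$, the \emph{vertices}, whose complement is a disjoint union
of open disks and of finitely many open annuli, the \emph{edges} (see
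\cite{abbr}). The vertices correspond to the components of $\mcal C_k$ and the
edges are the tubes of the nodes. They form the dual graph $\Gamma$. By the
residue theorem, the residues along the edges define a map
$\Res:\Omega(C)\to H_1(\Gamma,K)$. We call its kernel $\Omega^0(C)$.

\begin{lem}\label{dualizing}
Let $\omega$ be the dualizing sheaf of $\mcal C_O$.
\begin{enumerate}[(i)]
\item The map $H^0(\omega)\to H^0(\omega/p^n)$ is surjective for every $n$.
\item The map $\Res:H^0(\omega)\to H_1(\Gamma,O)$ is surjective.
\end{enumerate}
\end{lem}

\begin{proof}
The dimensions of $H^0(\omega)$ and $H^1(\omega)$ are the same on both fibers, so
the cohomology of $\omega$ commutes with base change. This gives (i). A section
of $\omega$ on $\mcal C_k$ is a form on the normalization with at most simple
poles above the nodes, and with opposite residues on the two branches of each
node. Its residues can be any element of $H_1(\Gamma,k)$. Thus (ii) follows from
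Nakayama's lemma.
\end{proof}

\begin{dfn}
For $\alpha\in\Omega(C)$ and $\beta,\gamma\in\Omega^0(C)$, let
\[
\delta_C(\alpha,\beta,\gamma)=\sum_e\ell(e)\Res_e(\alpha)\,I_e(\beta,\gamma)\in K,
\]
where $e$ runs over the edges, each with an arbitrary orientation.
\end{dfn}

\begin{lem}\label{degree}
The space $\Omega^0(C)$ and the form $\delta_C$ do not depend on the model. If
$f:C'\to C$ is finite, then $f^*\Omega^0(C)\subset\Omega^0(C')$ and
$\delta_{C'}(f^*\alpha,f^*\beta,f^*\gamma)=\deg(f)\,\delta_C(\alpha,\beta,\gamma)$.
\end{lem}

\begin{proof}
Refining a model subdivides the edges, and adds edges which lie in disks. All
residues vanish on the latter. This proves the first assertion.

Choose models such that the vertices of $C'$ are the preimages of the vertices of
$C$ (\cite[th. A]{abbr}). An edge of $C'$ which maps to a disk carries no residue.
The preimage of an edge $e$ is a union of edges $e'$, whose degrees $m$ over $e$
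add up to $\deg f$. Passing from $e$ to $e'$ divides the length by $m$ and
multiplies $\Res$ and $I$ by $m$. The formula follows.
\end{proof}

We will need the following facts from $p$-adic Hodge theory.

\begin{thm}\label{monodromy}
For every smooth projective variety $Z$ over $\Qp$ there is a linear endomorphism
$N$ of $H^*_{\mathrm{dR}}(Z_K)$ of degree $0$, such that:
\begin{enumerate}[(i)]
\item $N$ commutes with pullbacks, and $N(x\cup y)=Nx\cup y+x\cup Ny$;
\item if $Z$ is a curve, $N$ vanishes on $\Omega^0(Z)$ and, up to a nonzero
constant factor,
\[
\tr(N\alpha\cup\eta)=\sum_e\ell(e)\Res_e(\alpha)\Res_e(\eta)
\qquad(\alpha,\eta\in\Omega(Z)).
\]
\end{enumerate}
\end{thm}

Here $N$ is Fontaine's monodromy operator. Assertion (i) holds because the
$p$-adic \'etale cohomology of $Z$ is potentially semistable, and the comparison
with de Rham cohomology is compatible with pullbacks and products
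(\cite{tsuji}, \cite{dejong}). Assertion (ii) is the description by R. Coleman
and A. Iovita of $N$ as the residue map followed by the inclusion
$H^1(\Gamma,K)\subset H^1_{\mathrm{dR}}(Z_K)$ (\cite{ci}, \cite{ci2}).

\subsection{Curves with a large common part}\label{common}

Let $W$ be a curve with a semistable model $\mcal W$. Let $P_1,\dots,P_r$ be
points of $W$ which reduce to distinct smooth points of $\mcal W_k$. Write the
residue disk of $P_j$ as $\{v(z_j)>0\}$, with $z_j(P_j)=0$. For an integer
$n\geq1$, let
\[
W(n)=W^{\an}\setminus\bigcup_j\{v(z_j)>n\}.
\]
This compact analytic domain contains the edges of $\mcal W$. Its boundary
consists of the Gauss points $\zeta_j$ of the circles $\{v(z_j)=n\}$.

\begin{prop}\label{approx}
Let $Y$ be a curve, and let $W_0,\dots,W_{m-1}$ be disjoint analytic domains of
$Y^{\an}$, each identified with $W(n)$. For every
$\eta\in H^0(\mcal W_O,\omega)$ there is $\tilde\eta\in\Omega(Y)$ such that:
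\begin{enumerate}[(i)]
\item $\Res_e\tilde\eta=\Res_e\eta$ and $\|\tilde\eta-\eta\|_e\leq p^{-n}$ for every
edge $e$ in $W_0$;
\item $\Res_e\tilde\eta=0$ and $\|\tilde\eta\|_e\leq p^{-n}$ for every other edge.
\end{enumerate}
The edges are those of a model $\mcal Y$ whose vertices in each $W_i$ are the
$\zeta_j$ and the vertices of $\mcal W$.
\end{prop}

\begin{proof}
To get such a model, take any semistable model whose vertices include the
required points, and delete the other vertices which lie in the $W_i$.

The domain $W_0$ is the tube of an open subset $\mcal U_1$ of $\mcal Y_k$. The
union of $Y^{\an}\setminus W_0$ and of the circles $\{v(z_j)=n\}\subset W_0$ is the
tube of an open subset $\mcal U_2$. These two subsets cover $\mcal Y_k$, and the
tube of $\mcal U_1\cap\mcal U_2$ is the union of the circles. On the residue disk
of $P_j$ one has $\eta=z_jh_j\,dz_j/z_j$ with $|h_j|\leq1$. Hence $\eta$ is a
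section of $\omega$ on the formal completion of $\mcal Y_O$ along $\mcal U_1$,
and it is divisible by $p^n$ on $\mcal U_1\cap\mcal U_2$.

Extending $\eta$ by zero therefore gives a global section of $\omega/p^n$. By
lemma \ref{dualizing}(i), it lifts to some $\eta'\in H^0(\mcal Y_O,\omega)$. The
residues of $\eta$, extended by zero, form a cycle $c$ of the dual graph
$\Gamma$ of $\mcal Y$, and $\Res\eta'-c\in p^nH_1(\Gamma,O)$. By lemma
\ref{dualizing}(ii), one can add to $\eta'$ an element of
$p^nH^0(\mcal Y_O,\omega)$ so that the residue becomes exactly $c$.
\end{proof}

Note that these bounds do not depend on $Y$.

\section{Invariance under algebraic equivalence}

\subsection{Cycles on abelian varieties}

Let $A$ be an abelian variety. The universal cover $E$ of $A^{\an}$ is an
extension of an abelian variety $A'$ with good reduction by a torus, and this
construction is functorial \cite{bl}. Let $\Omega^0(A)\subset\Omega(A)$ be the
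space of forms whose pullback to $E$ comes from $A'$.

\begin{lem}\label{nores}
Let $\beta\in\Omega^0(A)$. The pullback of $\beta$ by any morphism from an open
annulus to $A^{\an}$ is exact. Moreover $N\beta=0$. If $A$ is the Jacobian of a
curve $Y$, restriction identifies $\Omega^0(A)$ with $\Omega^0(Y)$.
\end{lem}

\begin{proof}
An annulus is contractible, so the morphism lifts to $E$ and then maps to $A'$.
The residue field of a point of the annulus is $k$ or $k(T)$, and $A'_k$ contains
no rational curve. Every point therefore reduces to a closed point of $A'_k$. By
connectedness the image lies in one residue class. This is an open polydisk, on
which closed forms are exact.

In particular $\beta$ pulls back to an element of $\Omega^0(C)$ for every curve
$C\to A$. Choosing $C$ such that $H^1_{\mathrm{dR}}(A)\to H^1_{\mathrm{dR}}(C)$ is
injective, one gets $N\beta=0$. For a Jacobian, both spaces have dimension
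$g_Y-\dim H_1(\Gamma,K)$, by \cite{bl} and lemma \ref{dualizing}.
\end{proof}

Fix $\alpha\in\Omega(A)$ and $\beta,\gamma\in\Omega^0(A)$. We use the same
letters for their pullbacks, which are closed forms. If $Z=\sum n_iZ_i$ is a
$1$-cycle on $A$ and $C_i$ is the normalization of $Z_i$, let
\[
\delta(Z)=\sum n_i\,\delta_{C_i}(\alpha,\beta,\gamma).
\]
By lemma \ref{degree}, $\delta(g_*C)=\delta_C(\alpha,\beta,\gamma)$ for every
morphism $g$ from a curve $C$ to $A$.

\begin{thm}\label{invariance}
If $Z$ is algebraically equivalent to zero, then $\delta(Z)=0$.
\end{thm}

\begin{cor}\label{criterion}
If $\delta_Y\neq0$, the Ceresa cycle of $Y$ has infinite order modulo algebraic
equivalence.
\end{cor}

\begin{proof}
By lemma \ref{nores}, one can choose $\alpha,\beta,\gamma$ on the Jacobian with
$\delta(Y)\neq0$. The map $[-1]$ changes the sign of each of the three forms, so
$\delta(Y-[-1]_*Y)=2\delta(Y)$.
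\end{proof}

The rest of this section is the proof of theorem \ref{invariance}. In a family
of curves, $\delta$ is locally a sum of products of an analytic function and a
valuation. We will show that its derivative vanishes, and then that its slopes
vanish.

\subsection{Local form of $\delta$ in a family}

The algebraically trivial $1$-cycles are generated by the differences
$V_t-V_{t'}$, where $B$ is a curve and $V\subset A\times B$ is an integral surface
dominating $B$ (\cite[ex. 10.3.2]{fulton}). We may replace $B$ by a finite cover
and $V$ by the components of its pullback. We can thus assume that the generic
fiber of $V\to B$ is geometrically integral.

Mark three points on the normalization of this fiber and use the properness of
the moduli stack of stable pointed curves (\cite[2.24]{dejong}). After a further
finite cover, one gets a semistable model $\mcal B$ of $B$ and a proper flat
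family of nodal curves $\mcal S\to\mcal B$ whose generic fiber is this
normalization. Let $S=\mcal S\times_{\mcal B}B$. This surface is normal, and the
exceptional curves of its minimal resolution are rational. Hence the rational
map $g$ from $S$ to $A$ is a morphism, and $g_*S_t=V_t$. We have to show that
\[
\delta(t):=\delta(g_*S_t)
\]
does not depend on $t\in B(\Qp)$.

Let $b$ be a closed point of $\mcal B_k$, and let $\mcal U$ be a small enough
affine \'etale neighborhood of $b$ in $\mcal B$. By the local structure of nodal
curves, the singular locus of $\mcal S_{\mcal U}\to\mcal U$ is a disjoint union of
closed subschemes indexed by the nodes $e$ of $\mcal S_b$, and the completion of
$\mcal S_{\mcal U}$ along each of them has the form
\[
\Spf\mcal O(\mcal U)[[u,w]]/(uw-q_e),\qquad q_e\in\mcal O(\mcal U),\quad q_e\neq0.
\]
Let $U$ be the generic fiber of the $p$-adic completion of $\mcal U$. Shrinking
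$\mcal U$, we assume that:
\begin{itemize}
\item the components of $\mcal U_k$ are smooth, contain $b$ and meet only at $b$;
\item the zero set of $q_e$ in $\mcal U_k$ is $\{b\}$ or a union of components;
\item all the zeros of $q_e$ in $U$ lie in $\tube b$.
\end{itemize}
The set $U_e=\{|q_e|<1\}\subset U$ is connected, since it is the tube of a
connected set. Above it lies the domain
\[
T_e=\{|u|<1,\ |w|<1,\ uw=q_e\}.
\]
Its fiber at $t$ is an annulus of length $v(q_e(t))$ if $q_e(t)\neq0$. These
annuli are exactly the edges of the components of the normalization of
$\mcal S_t$.

On $\{|q_e|<|u|<1\}$, a closed $1$-form has an expansion
\[
\sum_nu^n\Big(a_n\frac{du}u+b_n\Big),\qquad a_n\in\mcal O(U_e),\quad
b_n\in\Omega^1(U_e),\quad da_n=nb_n.
\]
In particular $a_0$ is constant. It is zero for $\beta$ and $\gamma$, by lemma
\ref{nores}. Let $r_e=a_0(\alpha)$. If $q_e$ vanishes at some point, then $r_e=0$,
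because $\alpha$ is regular on the disk $w=0$ above that point. The series
\[
I_e=\sum_{n\neq0}\frac{a_n(\beta)a_{-n}(\gamma)}n
\]
is an analytic function on $U_e$: over an affinoid of $U_e$, the Cauchy estimates
for two different values of $|u|$ show that the numerators decrease
geometrically. One has
\begin{equation}\label{local}
\delta(t)=\sum_{e\,:\,0<|q_e(t)|<1}r_e\,v(q_e(t))\,I_e(t),\qquad t\in U(\Qp).
\end{equation}

\begin{lem}\label{derivative}
If $S_t$ is smooth, then $\sum_{e\,:\,|q_e(t)|<1}r_e\,v(q_e(t))\,dI_e(t)=0$.
\end{lem}

\begin{proof}
Let $\tau$ be a local parameter at $t$. Along $S_t$, write
$\beta\wedge\gamma=d\tau\wedge\eta$ with $\eta\in\Omega(S_t)$. One has
\[
dI_e=\sum_n\big(b_n(\beta)a_{-n}(\gamma)-a_n(\beta)b_{-n}(\gamma)\big).
\]
Hence the term of degree $0$ in $u$ of $\beta\wedge\gamma$ is $dI_e\wedge du/u$,
and $dI_e(t)=\Res_e(\eta)\,d\tau$. By theorem \ref{monodromy}(ii), it is enough to
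show that $N\alpha\cup\eta=0$ on $S_t$.

Let $S'$ be the minimal resolution of $S$. Since $S'$ is a surface,
$\alpha\wedge\beta\wedge\gamma=0$ on $S'$. Apply $N$ and use $N\beta=N\gamma=0$.
This gives $N\alpha\cup\beta\cup\gamma=0$ in
$F^2H^3_{\mathrm{dR}}(S'_K)=H^1(S'_K,\Omega^2)$. In other words, the image of
$N\alpha$ in $H^1(S'_K,\mcal O)$ has zero product with $\beta\wedge\gamma$. Restrict
this equality to $S_t$, where $d\tau$ identifies $\Omega^2_{S'}$ with
$\Omega^1_{S_t}$. One gets $N\alpha\cup\eta=0$.
\end{proof}

\subsection{Slopes}

\begin{lem}\label{slope}
Assume that $b$ is a node, and let $\tau$ be a coordinate on the annulus
$\tube b$. Let $\mcal A\subset\tube b$ be a concentric open annulus on which no
$q_e$ vanishes, and let $m_e$ be the slope of $v(q_e)$ as a function of $v(\tau)$
on $\mcal A$. Then $\sum_er_em_eI_e=0$ on $\tube b$.
\end{lem}

\begin{proof}
Rescale $\tau$ so that $\mcal A$ contains the circle $\mcal A_0=\{|\tau|=1\}$. It
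is enough to prove the identity at the points $t\in\mcal A_0(\Qp)$, and we may
shrink $\mcal A$ around $\mcal A_0$. For a $2$-form
$f\,\frac{du}u\wedge\frac{d\tau}\tau$ on a family of annuli over $\mcal A_0$, let
$\Res^2$ be the constant coefficient of $f$. It vanishes on exact forms. It can be
computed by first taking the residue in each fiber, so it only depends on $u$
through the orientation.

On $T_e$ above $\mcal A$, integration term by term gives
\[
\alpha=r_e\frac{du}u+\rho_e\frac{d\tau}\tau+(\text{an exact form}),\qquad\rho_e\in K.
\]
For $\beta$ and $\gamma$ both constants vanish, by lemma \ref{nores}. Write
$\beta=dF_e$ and let $J_e=\Res^2(F_e\,\gamma\wedge\alpha)$. This does not depend on
the choice of $F_e$, since $\gamma\wedge\alpha$ is exact. The opposite orientation
$\bar e$ is given by $w=q_e/u$, so that
\[
J_{\bar e}=-J_e,\qquad I_{\bar e}=-I_e,\qquad\rho_{\bar e}=\rho_e+r_em_e.
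\]
Call origin of $e$ the component of $\mcal S_b$ which carries the branch $w=0$. We
claim that, for every component $Z$ of $\mcal S_b$,
\begin{equation}\label{vertex}
\sum_{e\text{ of origin }Z}J_e=\sum_{e\text{ of origin }Z}\rho_eI_e(t).
\end{equation}
Summing over $Z$ gives $0=\sum_e(\rho_e-\rho_{\bar e})I_e(t)$, where each node is
now counted once. This is the lemma.

\smallskip

To prove \eqref{vertex}, we first trivialize the family along $Z$. Let
$\mcal V\subset\mcal S$ be an affine open subset, smooth over an affine open
subset of $\mcal B$, whose fiber at $b$ is a dense open subset $Z^\circ$ of $Z$.
Let $\mcal C$ be a smooth projective lift of the normalization $\widetilde Z$ of
$Z$, with generic fiber $C$, and let $\mcal C^\circ\subset\mcal C$ be an affine open
subset with special fiber $Z^\circ$. Let $R$ be the weak completion of
$\mcal O(\mcal C^\circ)[\tau^{\pm1}]$. The inclusion $\mcal A\subset\tube b$ defines
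a morphism $\Spec R\to\mcal B$ whose reduction is constant equal to $b$. By
smoothness, the projection $Z^\circ\times\Gm\to Z^\circ\subset\mcal V$ lifts to a
$\mcal B$-morphism over the $p$-adic completion of $R$. By Artin approximation for
weakly complete algebras (\cite[\S2.4]{vdp}), it also lifts to a $\mcal B$-morphism
$\Spec R\to\mcal V$.

For $P\in\widetilde Z\setminus Z^\circ$, let $z_P$ be a coordinate on the residue
disk of $P$ in $C^{\an}$. For $\varepsilon$ and $\mcal A$ small enough, we have
obtained a morphism over $\mcal A$
\[
\iota:C'\times\mcal A\to S^{\an},\qquad
C'=C^{\an}\setminus\bigcup_P\{|z_P|\leq1-\varepsilon\}.
\]
Let $E_P=\{1-\varepsilon<|z_P|<1\}\times\mcal A_0$. An element $h$ of $\iota^*\mcal
O(\mcal V)$ expands on $E_P$ as a Laurent series in $z_P$ and $\tau$ with integral
coefficients, and its reduction $\bar h$ lies in $k((z_P))$. Take $\varepsilon$ small
enough. If $\bar h$ has order $a$, then $h=cz_P^a(1+h')$ with $c\in O^\times$ and
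$|h'|<1$. If $\bar h=0$, then $|h|$ is bounded by a constant $<1$. By taking
quotients, the same holds for the pullback of any function on $\mcal S$ which is
regular at the generic point of $Z$. In particular $\iota(E_P)$ lies in the tube of
the image of $P$ in $\mcal S_b$.

Assume that $P$ is the branch $w=0$ of a node $e$. Let $\mathfrak n$ be the maximal
ideal of $\mcal S$ at $e$, and let $f,f'\in\mathfrak n$ be congruent to $u,w$ modulo
$\mathfrak n^2$. Then $\mathfrak n$ is generated by $f$, $f'$ and the maximal ideal
of $b$. On $E_P$ one has $|f|=|z_P|$, while the other generators have norm at most
$|z_P|^2$. Hence $|u-f|\leq|z_P|^2$, and
\begin{equation}\label{param}
\iota^*u=cz_P(1+h'),\qquad c\in O^\times,\quad|h'|<1.
\end{equation}
If $P$ is not above a node, the fibers of its tube are disks, so forms on this
tube have no residue along the fibers of $E_P$.

\smallskip

We now compute on $C'\times\mcal A$. Let $\alpha',\beta',\gamma'$ be closed
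$1$-forms on it, with $\beta'$ and $\gamma'$ exact on every $E_P$. Write
$\beta'=dF_P$ on $E_P$, and let
\[
\Theta(\alpha',\beta',\gamma')=\sum_P\Res^2(F_P\,\gamma'\wedge\alpha'),\qquad
\langle\beta',\gamma'\rangle_t=\sum_P\Res_P(F_P\gamma'|_{C'\times\{t\}}).
\]
By what precedes, the left side of \eqref{vertex} is
$\Theta(\iota^*\alpha,\iota^*\beta,\iota^*\gamma)$, and the sum of the $I_e(t)$ over
the edges of origin $Z$ is $\langle\iota^*\beta,\iota^*\gamma\rangle_t$.

Both expressions vanish if one of the arguments is $dh$ with
$h\in\mcal O(C'\times\mcal A)$. Indeed, according as $\alpha'$, $\beta'$ or
$\gamma'$ equals $dh$, the form $F_P\gamma'\wedge\alpha'$ is equal, up to an exact
form, to $h\beta'\wedge\gamma'$, $h\gamma'\wedge\alpha'$ or
$-h\beta'\wedge\alpha'$. These are defined on all of $C'\times\mcal A$, and the
residue theorem applies in each fiber. The argument for
$\langle\ ,\ \rangle_t$ is the same.

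A closed form $\sum\tau^n(\eta_n+f_n\,d\tau/\tau)$ on $C'\times\mcal A$ satisfies
$df_n=n\eta_n$. It is therefore equal to $\eta_0+f_0\,d\tau/\tau$ up to an exact
form, and $f_0$ is constant. By lemma \ref{nores}, $f_0=0$ for $\iota^*\beta$ and
$\iota^*\gamma$. Thus, modulo exact forms,
\[
\iota^*\alpha\equiv\alpha_0+\rho\frac{d\tau}\tau,\qquad
\iota^*\beta\equiv\beta_0,\qquad\iota^*\gamma\equiv\gamma_0,
\]
where $\alpha_0,\beta_0,\gamma_0$ are forms on $C'$. By \eqref{param},
$\iota^*(du/u)-dz_P/z_P$ is exact on $E_P$. Hence $\rho_e=\rho$ for every $e$ of
origin $Z$. Since $\gamma_0\wedge\alpha_0=0$, one gets
\[
\Theta(\iota^*\alpha,\iota^*\beta,\iota^*\gamma)
=\rho\,\langle\beta_0,\gamma_0\rangle_t
=\rho\,\langle\iota^*\beta,\iota^*\gamma\rangle_t,
\]
which is \eqref{vertex}.
\end{proof}

\begin{proof}[Proof of theorem \ref{invariance}]
In \eqref{local}, keep only the nodes with $r_e\neq0$. The corresponding $q_e$ have
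no zero on $U$. Let $L$ be a component of $\mcal U_k$, and let $L^\circ$ be its
intersection with the smooth locus of $\mcal U_k$. Then $v(q_e)$ is equal to a
constant $c_e\geq0$ on $\tube{L^\circ}$. If $c_e>0$, then $\tube L\subset U_e$. Hence
\[
G=\sum_{c_e>0}r_ec_eI_e
\]
is analytic on the connected space $\tube L$. One has $\delta=G$ on
$\tube{L^\circ}$, and $dG=0$ there by lemma \ref{derivative}. So $G$ is constant.

If $b$ is a node, choose $\tau$ such that $v(\tau)$ tends to $0$ at the end of
$\tube b$ which corresponds to $L$. Then $v(q_e)=c_e+m_ev(\tau)$ on $\tube b$, and
lemma \ref{slope} gives
\[
\delta=G+v(\tau)\sum_er_em_eI_e=G\qquad\text{on }\tube b.
\]
In all cases $\delta$ is constant on $\tube L$. These tubes all contain $\tube b$,
so $\delta$ is constant on $U$. Every closed point of $\mcal B_k$ thus has a
Zariski neighborhood on the tube of which $\delta$ is constant. Since $\mcal B_k$
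is connected, $\delta$ is constant.
\end{proof}

\section{\'Etale covers which approximate a ramified cover}

In this section $X$ is a curve of genus at least $2$.

\subsection{Sections outside a disk}

We use resolution of nonsingularities in the following form.

\begin{thm}[{\cite[th. A]{mt}; \cite{lepage} for Mumford curves}]\label{rns}
For every point $x\in X^{\an}$ of type $2$, there is a connected finite \'etale
cover $Y\to X$ such that some vertex of the stable model of $Y$ maps to $x$.
\end{thm}

\begin{lem}\label{cyclic}
Let $\mcal Y$ be a semistable model of a curve $Y$, and let $V$ be the tube of an
open subset of $\mcal Y_k$. Assume that $Y^{\an}\setminus V$ contains a vertex of
positive genus, or an edge which does not disconnect the dual graph. Then, for
every $m$ prime to $p$, $Y$ has a connected \'etale $\Z/m\Z$-cover which is split
over $V$.
\end{lem}

\begin{proof}
In the first case, take a connected \'etale $\Z/m\Z$-cover of the normalization
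of the corresponding component, take the trivial cover of the union of the other
components, and glue them at the nodes. In the second case, take the trivial
cover, and shift its gluing by $1$ at the corresponding node. This gives a
connected \'etale cover of $\mcal Y_k$. Its lift to $\mcal Y$ has the required
property.
\end{proof}

A stronger form of the next lemma, with control of all the degrees above the
disk, is proved in \cite{openai}. We only need the following statement, which
follows quickly from theorem \ref{rns}.

\begin{lem}\label{sheet}
Let $D\subset X^{\an}$ be the tube of a smooth closed point of a semistable
reduction. There is a connected finite \'etale cover of $X$ of degree $>1$ which
has a section over $U=X^{\an}\setminus D$.
\end{lem}

\begin{proof}
Assume the contrary. Then the image of the profinite fundamental group of $U$ in
that of $X$ lies in no proper open subgroup, so it is the whole group. Hence the
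preimage of $U$ is connected in every connected finite \'etale cover of $X$.

By theorem \ref{rns}, there is such a cover $f:Y\to X$ whose stable model has a
vertex $y$ above $D$. Choose a semistable model of $Y$ whose vertices include the
preimages of the boundary point of $D$. Then $f^{-1}(U)$ is the tube of an open
subset of the special fiber. By lemma \ref{cyclic} with $m=2$, the vertices
outside $f^{-1}(U)$ have genus $0$, and each edge outside $f^{-1}(U)$ disconnects
the dual graph. Since $f^{-1}(U)$ is connected, the vertices outside it form trees
of rational curves, each attached by a single node. Such trees are contracted in
the stable model. This contradicts the choice of $y$.
\end{proof}

\subsection{Gluing}

Let us say that a subset of an analytic curve \emph{has positive genus} if it
contains a point of type $2$ of positive genus or a subset homeomorphic to a
circle. This property passes to the preimage by a finite morphism of curves. In
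the first case this is L\"uroth's theorem. In the second case, the preimage of
the circle is a finite graph without leaves.

\begin{prop}\label{gluing}
Let $W\to X$ be a ramified Galois cover whose group $G$ has exponent $2$. Let
$P_1,\dots,P_r$ be its ramification points, and define $W(n)$ as in
\S\ref{common}. For every $n$, there is a connected finite \'etale cover $Y\to X$
such that $Y^{\an}$ contains an analytic domain isomorphic to $W(n)$ whose
complement has positive genus.
\end{prop}

\begin{proof}
Around the branch points $x_i\in X$, choose small disks $D_i^+=\{v(t_i)>0\}$ with
$t_i(x_i)=0$. We take them so small that:
\begin{itemize}
\item their closures are disjoint, and lie in residue disks of the stable model;
\item their preimages in $W^{\an}$ do not meet $W(n)$;
\item above $D_i^+$, the cover $W$ is a disjoint union of copies of $z^2=t_i$.
\end{itemize}
Let $D_i=\{v(t_i)>1\}$ and $R_i=\{0<v(t_i)<1\}$, and let
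\[
U^-=X^{\an}\setminus\bigcup_iD_i^+,\qquad U^\circ=U^-\cup\bigcup_iR_i,\qquad
U=X^{\an}\setminus\bigcup_iD_i.
\]
Apply lemma \ref{sheet} to each $D_i$ and take a component of the fiber product.
One gets a connected finite \'etale cover $f:Y_0\to X$ with a section $\sigma$ over
$U$ which extends to none of the $D_i$. Let
$\Sigma=Y_0^{\an}\setminus\sigma(U^-)$. The open subsets $\sigma(U^\circ)$ and
$\Sigma$ cover $Y_0^{\an}$, and their intersection is the disjoint union of the
annuli $\sigma(R_i)$.

Every connected component of $\Sigma$ contains some $\sigma(R_i)$, because $Y_0$ is
connected. It thus contains the component of $f^{-1}(D_i^+)$ in which
$\sigma(R_i)$ lies. That component has degree $>1$ over $D_i^+$, since $\sigma$ does
not extend. It therefore meets a component $U'\neq\sigma(U)$ of $f^{-1}(U)$. Since
$U$ has positive genus, so does $U'$. We have shown that every component of
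$\Sigma$ contains a subset of positive genus which is disjoint from $\sigma(U)$.

Glue to $\Sigma$, along each $\sigma(R_i)$, the disk
$\{v(t_i)<1\}\cup\{\infty_i\}$ of $\P^1$. The result $\overline\Sigma$ is a proper
smooth analytic curve. It is therefore algebraic, and all its components have
genus at least $1$. We claim that $\overline\Sigma\setminus\{\infty_i\}_i$ carries a
torsor under the quaternion group $Q$ of order $8$, with monodromy $-1$ at every
$\infty_i$. On each component, use the presentation
$\prod[a_j,b_j]\prod c_i=1$ of the fundamental group, and send every $c_i$ to
$-1$. If the number of punctures is odd, send $a_1,b_1$ to generators of $Q$.
Send all the remaining generators to $1$. This proves the claim.

A Galois \'etale cover of a disk of degree prime to $p$ is trivial
(\cite[\S6.3]{berk}). Hence, on the added disk, the torsor becomes trivial after
pullback by $z^2=t_i$. Its restriction to $\sigma(R_i)$ is thus a disjoint union of
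four copies of $z^2=t_i$.

Take $|G|$ copies of this torsor over $\Sigma$, and eight copies of
$W|_{U^\circ}$ over $\sigma(U^\circ)$. Over each $\sigma(R_i)$, both covers consist
of $4|G|$ copies of $z^2=t_i$. They can therefore be glued into a finite \'etale
cover of $Y_0^{\an}$. This cover is algebraic, and it is defined over $\Qp$. Let
$Y$ be a component which contains a copy of the connected space $W|_{U^\circ}$.
Then $Y^{\an}$ contains $W(n)$. The preimage in $Y^{\an}$ of any of the sets $U'$ has
positive genus and is disjoint from $W(n)$.
\end{proof}

\section{Ceresa cycles}

\subsection{A curve of genus $5$}

Let $C$ be the $(\Z/2\Z)^2$-cover of the line with coordinate $s$ defined by
\[
y^2=1-s^4,\qquad z^2=1-(p/s)^4.
\]

\begin{prop}\label{example}
One has $\delta_C\neq0$.
\end{prop}

\begin{proof}
The cover has eight branch points, and it is unramified at $0$ and $\infty$. So $C$
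has genus $5$, and the forms
\[
\alpha=\frac{ds}{syz},\qquad\beta=\frac{ds}y,\qquad\gamma=\frac{d(p/s)}z
\]
are holomorphic. Over $\{v(s)<1\}\cup\{\infty\}$, the function $1-(p/s)^4$ is a
square. Over this region $C$ thus consists of two copies of the elliptic curve
$y^2=1-s^4$, which has good reduction. The same holds over $\{v(s)>0\}$, with $s$
replaced by $p/s$. The stable reduction of $C$ therefore has four elliptic
components, and its edges are the four annuli above $\{0<v(s)<1\}$. Each of them
has length $1$ and coordinate $s$.

Let $c_n=4^{-n}\binom{2n}n\in\Z_p$. On each edge there are signs
$\epsilon,\epsilon'$ such that
\[
\frac1y=\epsilon\sum_{n\geq0}c_ns^{4n},\qquad
\frac1z=\epsilon'\sum_{n\geq0}c_n(p/s)^{4n}.
\]
Hence $\beta,\gamma\in\Omega^0(C)$, and
\[
\Res_e\alpha=\epsilon\epsilon'\sum_{n\geq0}c_n^2p^{4n},\qquad
I_e(\beta,\gamma)=-\epsilon\epsilon'\sum_{n\geq0}\frac{c_n^2p^{4n+1}}{4n+1}.
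\]
In both series the term $n=0$ is strictly larger than all the others. The four
edges give the same contribution, so $v(\delta_C(\alpha,\beta,\gamma))=1$.
\end{proof}

\subsection{\'Etale covers}

\begin{thm}\label{main}
Let $X$ be a curve of genus at least $2$ over an algebraically closed field $F$ of
characteristic $0$. There is a connected finite \'etale cover $Y\to X$ such that
the Ceresa cycle of $Y$, and of every curve dominating $Y$, has infinite order
modulo algebraic equivalence.
\end{thm}

\begin{proof}
If $Y'\to Y$ has degree $d$, the norm map sends the Ceresa class of $Y'$ to $d$
times that of $Y$. It is thus enough to treat $Y$. The curve $X$ is defined over
an algebraically closed subfield $F_0$ of finite transcendence degree, and $F_0$
embeds in $\Qp$. An extension of algebraically closed fields changes neither the
finite \'etale covers of $X$ nor, by specialization, the algebraic triviality of a
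given cycle. We may therefore assume $F=\Qp$.

Choose a finite morphism $s:X\to\P^1$ which is unramified above $1$, and let $W$
be a component of the normalization of $X\times_{\P^1}C$. Then $W\to X$ is a
ramified Galois cover whose group has exponent $2$. By proposition \ref{example}
and lemma \ref{degree}, there are $\alpha\in\Omega(W)$ and
$\beta,\gamma\in\Omega^0(W)$ such that
\[
\delta_0:=\delta_W(\alpha,\beta,\gamma)\neq0.
\]
Let $\mcal W$ be a semistable model in which the ramification points reduce to
distinct smooth points. After scaling, the three forms lie in
$H^0(\mcal W_O,\omega)$. Choose $n$ such that
\begin{equation}\label{choice}
|\ell(e)|\,\kappa_e\,p^{-n}<|\delta_0|\qquad\text{for every edge $e$ of $\mcal W$,}
\end{equation}
where $|\ell(e)|$ is the $p$-adic norm of the rational number $\ell(e)$.

Let $Y$ be the cover given by proposition \ref{gluing} for this $n$. Let
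$\tilde\alpha,\tilde\beta,\tilde\gamma$ be the forms given by proposition
\ref{approx}, with $m=1$. Then $\tilde\beta,\tilde\gamma\in\Omega^0(Y)$, and
\[
\delta_Y(\tilde\alpha,\tilde\beta,\tilde\gamma)=
\sum_{e\text{ edge of }\mcal W}\ell(e)\Res_e(\alpha)\,I_e(\tilde\beta,\tilde\gamma).
\]
By \eqref{bound},
$|I_e(\tilde\beta,\tilde\gamma)-I_e(\beta,\gamma)|\leq\kappa_ep^{-n}$. Hence
$|\delta_Y(\tilde\alpha,\tilde\beta,\tilde\gamma)-\delta_0|<|\delta_0|$ by
\eqref{choice}. So $\delta_Y\neq0$, and corollary \ref{criterion} applies.
\end{proof}

\begin{thm}\label{rank}
For $X$ as in theorem \ref{main}, there are $c>0$ and connected finite \'etale
covers $Y\to X$ of arbitrarily large genus such that
$\dim_\Q\Griff^2(Y^3)\otimes\Q\geq c\,g_Y^2$.
\end{thm}

\begin{proof}
The cycles used below can be defined over $F_0$, so we may again assume $F=\Qp$.
Keep the notation of the previous proof, and write $Y_1$ for the cover constructed
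there. Let $m$ be prime to $p$. The complement of $W(n)$ in $Y_1^{\an}$ has
positive genus. By lemma \ref{cyclic}, there is a connected \'etale
$\Z/m\Z$-cover $Y\to Y_1$ which is split over $W(n)$. Let $\theta$ be a generator
of its Galois group. Then $Y^{\an}$ contains $m$ disjoint copies
$W_i=\theta^iW_0$ of $W(n)$. Let $\tilde\alpha,\tilde\beta,\tilde\gamma$ now denote
the forms on $Y$ given by proposition \ref{approx}.

Let $\Delta$ be the modified diagonal cycle of $Y^3$ for some base point. It is
homologically trivial \cite{gs}. It is the sum of the small diagonal and of six
terms, on each of which at least one of the three coordinates is constant. For
$i,j\in\Z/m\Z$, let $\Delta_{ij}=(1\times\theta^i\times\theta^j)_*\Delta$.

Embed $Y^3$ in the cube $A$ of the Jacobian of $Y$. For $a,b\in\Z/m\Z$, let
$\delta_{ab}$ be the invariant of $1$-cycles on $A$ defined by the forms
\[
\mathrm{pr}_1^*\tilde\alpha,\qquad
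\mathrm{pr}_2^*(\theta^{-a})^*\tilde\beta,\qquad
\mathrm{pr}_3^*(\theta^{-b})^*\tilde\gamma.
\]
The last two lie in $\Omega^0(A)$, by lemma \ref{nores}. By theorem
\ref{invariance}, $\delta_{ab}$ induces a homomorphism $\Griff^2(Y^3)\to K$. It
vanishes on a curve with a constant coordinate. Hence
\[
\delta_{ab}(\Delta_{ij})=\sum_e\ell(e)\Res_e(\alpha)\,
I_e\big((\theta^{i-a})^*\tilde\beta,(\theta^{j-b})^*\tilde\gamma\big),
\]
where $e$ runs over the edges of $\mcal W$ in $W_0$.

If $(i,j)=(a,b)$, this number has norm $|\delta_0|$, as in the previous proof.
Otherwise, on each of these edges, one argument of $I_e$ has norm at most
$p^{-n}$ and the other has norm at most $1$. The number then has norm
$<|\delta_0|$, by \eqref{bound} and \eqref{choice}. The matrix
$(\delta_{ab}(\Delta_{ij}))$ is therefore invertible, and the $m^2$ classes
$\Delta_{ij}$ are linearly independent over $\Q$. Since $g_Y\leq m\,g_{Y_1}$, one
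can take $c=g_{Y_1}^{-2}$.
\end{proof}

\end{document}
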